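\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}

\title{Complete manifolds with pinched intermediate Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Ric_k$ denote the $k$-th intermediate Ricci curvature. We show that if $n\geq2k+2$, then every connected complete Riemannian $n$-manifold with $\Ric_k\geq\varepsilon R\geq0$ for some $\varepsilon>0$ is compact or flat.
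\end{abstract}
\maketitle

\section{Introduction}

A positive constant lower bound for the Ricci curvature forces a complete manifold to be compact. The following conjecture asks for a scale-invariant version of this fact. Here $R$ is the scalar curvature.

\begin{conj}[Hamilton--Ni]\label{conj}
A connected complete Riemannian manifold of dimension $n\geq3$ with $\Ric\geq\varepsilon Rg\geq0$ for some $\varepsilon>0$ is compact or Ricci-flat.
\end{conj}

The case $n=3$ is Hamilton's, and the general formulation goes back to Ni \cite{Ni}. Dimension three was settled through work of Chen--Zhu \cite{CZ}, Lott \cite{Lott3}, Deruelle--Schulze--Simon \cite{DSS} and Lee--Topping \cite{LT}. After partial results of Liu--Ni \cite{LN} and Yin \cite{Yin1}, Deng--Ji \cite{DJ} proved the conjecture for K\"ahler manifolds. Yin \cite{Yin2} then found Riemannian counterexamples in every dimension $n\geq4$, and determined for $n\leq10$ how large $\varepsilon$ must be to exclude them.

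It remains to understand which pinching conditions give compactness for \emph{every} pinching constant. In higher dimensions, the known conditions of this kind come from curvature cones preserved by the Ricci flow. Ni--Wu \cite{NW} treated the curvature operator and Brendle--Schoen \cite{BS} the complex sectional curvature, both for bounded curvature. The strongest result is that of Deruelle--Lee--Schulze--Simon--Topping \cite{DLSST}: PIC1 pinched manifolds are compact or flat. As far as we know, the literature leaves the question open even for pinched sectional curvature.

We consider the conditions lying between sectional and Ricci curvature. For $1\leq k\leq n-1$, write $\Ric_k\geq f$ if $\sum_{i=1}^kK(v,e_i)\geq f$ for all orthonormal $v,e_1,\dots,e_k$. The condition
\begin{equation}\label{eq:pinch}
\Ric_k\geq\varepsilon R\geq0
\end{equation}
becomes weaker as $k$ increases. For $k=1$ it is pointwise pinching of the sectional curvature, and for $k=n-1$ it is the hypothesis of Conjecture~\ref{conj}.

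\begin{theorem}\label{thm:main}
Let $n\geq2k+2$, and let $(M^n,g)$ be a connected complete Riemannian manifold satisfying \eqref{eq:pinch} for some $\varepsilon>0$. Then $M$ is compact or flat.
\end{theorem}

There is no assumption on volume growth or on the size of the curvature. PIC1 pinching implies \eqref{eq:pinch} with $k=2$, so for $n\geq6$ the theorem contains the main result of \cite{DLSST}. The case $k=1$, together with \cite{LT} for $n=3$, gives the following.

\begin{corollary}
Let $M$ be connected and complete, of dimension at least three. If $K_{\min}(x)\geq\varepsilon K_{\max}(x)\geq0$ for all $x$ and a fixed $\varepsilon>0$, then $M$ is compact or flat.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a quantitative statement, which also has content for compact manifolds. It turns pointwise pinching into global pinching.

\begin{theorem}\label{thm:global}
Let $(M,g)$ satisfy the hypotheses of Theorem~\ref{thm:main} and not be flat. For every $\lambda>1$ there are a metric $\tilde g$ and a constant $\kappa>0$ with
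\[
\lambda^{-1}g\leq\tilde g\leq\lambda g,\qquad \Ric_k(\tilde g)\geq\kappa,\qquad|\Rm(\tilde g)|\leq C(n,\varepsilon,\lambda)\,\kappa .
\]
\end{theorem}

Some restriction on $k$ is necessary by \cite{Yin2}. We do not know whether ours is optimal: the proof does not cover $n/2-1<k\leq n-2$.

The first part of the proof is local. As in \cite{DJ}, the starting point is the contracted Bianchi identity. It implies that wherever a pinched metric stops being almost Euclidean, it carries a definite amount of curvature. This lets us replace $g$ by a nearby metric with
\[
\Ric_k\geq c\,r^{-2},\qquad|\Rm|\leq Cr^{-2}
\]
for a Lipschitz function $r>0$.

The second part bounds the diameter by a multiple of $\inf r$. If there is no such bound, we obtain a possibly collapsed limit on which $r$ vanishes somewhere. Its collapsed directions are described by local Killing fields. By Morse theory, these fields become globally defined and commute after we pass to local covers. A maximum principle then produces orbits of dimension at most $k+1$ at points where $r$ is arbitrarily small. On the other hand, a Jacobian estimate shows that such orbits have codimension at most $k$. Hence $n\leq2k+1$.

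Several ingredients have precedents. Doubling for positive divergence-free tensors is a case of the theory of adjoint solutions \cite{FS}, and such tensors were applied to pinched metrics by Gao--Liu--Zhang \cite{GLZ}. Our use of harmonic charts and blow-up follows Anderson \cite{And} and Petersen--Wei--Ye \cite{PWY}. The Morse theory of partially concave functions is Wu's \cite{Wu}. That simple connectivity makes collapsing symmetries abelian was exploited by Rong \cite{Rong}. Our maximum principle adapts Mouill\'e's extension \cite{Mou} of the Berger--Sugahara lemma on closed manifolds.

Section~\ref{sec:prelim} treats the linearized pinching condition and the second variation. Section~\ref{sec:reg} constructs the regularized metric. Section~\ref{sec:limit} studies collapsed limits, and Section~\ref{sec:proof} proves the theorems. Appendix~\ref{app} constructs an auxiliary metric.

\section{Preliminaries}\label{sec:prelim}

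Note that $n\geq2k+2$ implies $k\leq n-3$. Only this weaker inequality is used before Section~\ref{sec:limit}. Until then, positive constants $c,C$ depend only on $n$ and $\varepsilon$ unless indicated. We write $\delta$ for the Euclidean metric and $B_s(z)$, $B_s=B_s(0)$ for Euclidean balls.

\subsection*{The linearized pinching condition}
For an algebraic curvature tensor $T$ on $\mathbb R^n$, let $\mu$ be its scalar curvature and $G=\frac12\mu\delta-\Ric(T)$ its Einstein tensor. The tensors with $\Ric_k\geq\varepsilon\mu\geq0$ form a closed convex cone $\mathcal C_\varepsilon$. If $k\leq n-2$ and $T\in\mathcal C_\varepsilon$, then
\begin{equation}\label{eq:alg}
|T|\leq C\mu,\qquad c\mu\,\delta\leq G\leq(\tfrac12-c)\mu\,\delta .
\end{equation}
Indeed, averaging gives $\Ric_j\geq\varepsilon\mu$ for $j\geq k$. Taking $j=n-2$ gives $K(v,w)\leq\Ric(v,v)\leq\mu$, and then $K\geq-(k-1)\mu$. It also gives the lower bound for $G$, since $2G(w,w)$ is the scalar curvature of $T|_{w^\perp}$ for unit $w$. The upper bound is the case $j=n-1$.

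For a continuous symmetric two-tensor $h$ on a connected open set $\Omega\subset\mathbb R^n$, let $T=\cR h$ be the derivative of $\Rm(\delta+th)$ at $t=0$, taken as a distribution. Then $\Div G=0$. For smooth $h$, pairing with the position vector gives
\begin{equation}\label{eq:poh}
\frac{n-2}2\int_{B_s(z)}\mu=s\int_{\partial B_s(z)}G(\nu,\nu).
\end{equation}
We call $h$ \emph{pinched} if $\int\zeta T\in\mathcal C_{\varepsilon/2}$ for all test functions $\zeta\geq0$. Then $T$ is a measure and $\mu\geq0$.

\begin{lemma}\label{lem:lin}
Let $k\leq n-2$ and let $h$ be pinched.
\begin{enumerate}
\item[(i)] If $B_{4s}(z)\Subset\Omega$, then $\mu(B_{2s}(z))\leq C\mu(B_s(z))$. Hence for each compact set $A$ and ball $B$ in $\Omega$ we have $\mu(A)\leq C_{A,B,\Omega}\,\mu(B)$.
\item[(ii)] For some $\beta=\beta(n,\varepsilon)\in(0,1)$, the function $s^{2-n-\beta}\mu(B_s(z))$ is nondecreasing.
\item[(iii)] Suppose that $k\leq n-3$ and $\Omega=\{z_n>0\}$, and that $\mu(B_{cz_n}(z))\leq Cz_n^{n-2}$ for all $z\in\Omega$ and some $c,C>0$. Then $\mu=0$.
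\end{enumerate}
\end{lemma}

\begin{proof}
By mollification we may assume that $h$ is smooth. For (i), scale so that $B_{4s}(z)=B_1$, and let $\zeta=(1-|z|^2)_+^p$. For large $p$, \eqref{eq:alg} gives $\langle G,\nabla^2\zeta\rangle\geq c(1-|z|^2)_+^{p-2}\mu$ outside $B_{1/4}$. Since $\int\langle G,\nabla^2\zeta\rangle=0$, the first claim follows. The second follows from chains of balls. Part (ii) follows from \eqref{eq:alg} and \eqref{eq:poh}.

For (iii), choose $\Lambda$ with $|G(e_n,\cdot)|\leq\Lambda G_{nn}$. Since $\Div G=0$, the integral $\int_{|z'|\leq s+\Lambda t}G_{nn}(z',t)\,dz'$ is nondecreasing in $t$. Fix $t_0>0$, let $s\geq t_0$, and average over $t\in[s,2s]$. The hypothesis gives
\[
\int_{|z'|\leq s}G_{nn}(z',t_0)\,dz'\leq Cs^{n-3}.
\]
The restriction of $h$ to the hyperplane $\{z_n=t_0\}$ is pinched and has linearized scalar curvature $2G_{nn}$. As $k\leq(n-1)-2$, part (ii) applies in dimension $n-1$. Letting $s\to\infty$ shows that $G_{nn}$, and hence $\mu$, vanishes on the hyperplane.
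\end{proof}

\subsection*{Controlled metrics and second variation}
A metric $g$ and a smooth function $r>0$ form a \emph{controlled pair}, with constants $a\in(0,1]$ and $A_l$, if for all $l\geq0$
\begin{equation}\label{eq:control}
\Ric_k\geq ka\,r^{-2},\qquad|\nabla r|\leq1,\qquad r^{l+2}|\nabla^l\Rm|+r^{l}|\nabla^{l+1}r|\leq A_l .
\end{equation}
Put $\theta=a/64$. Let $\gamma:[0,L]\to M$ be a unit speed geodesic ending at $x$. Extend $v\in T_xM$ to a parallel field, and let $\bar d(\exp_xv)$ be the length of $t\mapsto\exp_{\gamma(t)}(tv(t)/L)$. This function is smooth near $x$. If $\gamma$ is minimizing, it is an upper support function at $x$ for the distance from $\gamma(0)$. At $x$ we have $\nabla\bar d=\gamma'$ and $\nabla^2\bar d(\gamma',\cdot)=0$. For a $j$-plane $P\perp\gamma'(L)$ with $j\geq k$, the second variation formula gives
\begin{equation}\label{eq:index}
\tr_P\nabla^2\bar d\leq jI(L),\qquad I(L):=\frac1L-a\int_0^L\frac{t^2\,dt}{L^2\,r(\gamma(t))^2}\leq\frac1L .
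\end{equation}

\begin{lemma}\label{lem:index}
\textup{(i)} If $r(\gamma(0))\leq L$, then $I(L)\leq(1-\theta)/L$.

\textup{(ii)} If $r(x)\leq\theta L$, then $I(L)\leq-\theta/r(x)$.

\textup{(iii)} If $\gamma$ is minimizing, then $r(\gamma(t))\geq\theta\min(t,L-t)$.
\end{lemma}

\begin{proof}
In (i) we have $r\leq2L$ along $\gamma$, so the integral is at least $1/(12L)$. In (ii), the interval $[L-r(x),L]$ contributes at least $1/(16r(x))$ to the integral. If (iii) failed at $t$, we could apply (ii) to both parts of $\gamma$. The sum of the two support functions would have a local minimum at $\gamma(t)$, and yet its Hessian would have negative trace on a $k$-plane.
\end{proof}

\section{Regularization at the curvature scale}\label{sec:reg}

This section proves the following result.

\begin{theorem}\label{thm:reg}
Let $k\leq n-3$ and $\lambda>1$. Suppose $(M^n,g)$ is connected, complete and not flat, and satisfies \eqref{eq:pinch}. Then there is a controlled pair $(\tilde g,r)$ with $\lambda^{-1}g\leq\tilde g\leq\lambda g$, whose constants depend only on $n,\varepsilon,\lambda$.
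\end{theorem}

\subsection*{Almost Euclidean charts}
Fix $\alpha=\beta/4$.

\begin{lemma}\label{lem:chart}
Let $g$ be a smooth metric on $B_1$ satisfying \eqref{eq:pinch}, with $\|g-\delta\|_{C^\alpha}\leq e$ and $e$ small. After a change of coordinates on $B_{3/4}$ which fixes $0$ and is $Ce$-close to the identity in $C^{1,\alpha}$, we have, for all $B_t(z)\subset B_{1/2}$,
\[
\|g-\delta\|_{C^{3\alpha/2}(B_{1/2})}\leq Ce,\qquad\int_{B_{1/2}}|\partial g|^2\leq Ce^2,\qquad\int_{B_t(z)}|\Rm|\leq Ce\,t^{n-2+\alpha}.
\]
\end{lemma}

\begin{proof}
Solve the Dirichlet problem to pass to harmonic coordinates. Schauder estimates give the stated closeness. In these coordinates
\begin{equation}\label{eq:coord}
\Rm=\cR(g-\delta)+O(|\partial g|^2),\qquad\Delta_gg_{ij}=-2\Ric_{ij}+O(|\partial g|^2),
\end{equation}
and the components of $\Rm$ lie in $\mathcal C_{\varepsilon/2}$. Fix a center $z$. Let $m(t)$ be the integral over $B_t(z)$ of the scalar curvature of these components with respect to $\delta$. By \eqref{eq:alg} it is comparable to $\int_{B_t(z)}|\Rm|$. Let $D(t)=\int_{B_t(z)}|\partial g|^2$.

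Take a cutoff $\zeta$ for $B_t(z)$, and note that $|g-g(z)|\leq Cet^\alpha$ on its support. Test the trace of the first equation in \eqref{eq:coord} with $\zeta^2$, and the second with $\zeta^2(g-g(z))$. This gives
\begin{align*}
\int\zeta^2|\Rm|&\leq Cet^{n-2+\alpha}+C\int\zeta^2|\partial g|^2,\\
\int\zeta^2|\partial g|^2&\leq Ce^2t^{n-2+2\alpha}+Cet^\alpha\int\zeta^2(|\Rm|+|\partial g|^2).
\end{align*}
Hence $m(t)\leq Cet^{n-2+\alpha}$ and $D(t)\leq Ce^2t^{n-2+2\alpha}$, which proves the last two estimates.

By \eqref{eq:poh} and \eqref{eq:coord}, we have $(n-2+\beta)m\leq tm'+C(D+tD')$. Integrating from $t$ to a fixed radius, and using $2\alpha<\beta$, improves the bound to $m(t)\leq Cet^{n-2+2\alpha}$. Let $u$ be the $g$-harmonic function on $B_t(z)$ with the boundary values of $g_{ij}$. Then $|g_{ij}-u|\leq Cet^\alpha$, and so
\[
\int_{B_t(z)}|\partial(g_{ij}-u)|^2\leq Cet^\alpha(m(t)+D(t))\leq Ce^2t^{n-2+3\alpha}.
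\]
The interior gradient estimate for $u$ now gives $D(s)\leq C(s/t)^nD(t)+Ce^2t^{n-2+3\alpha}$ for $s\leq t$. The usual iteration yields $D(t)\leq Ce^2t^{n-2+3\alpha}$, and Morrey's lemma gives the H\"older bound.
\end{proof}

\begin{corollary}\label{cor:blow}
Let $\eta_i\to0$. Let $g_i$ be metrics on $\Omega$ satisfying \eqref{eq:pinch}, such that $(g_i-\delta)/\eta_i$ is locally bounded in $C^\alpha$. Then a subsequence of these tensors converges locally uniformly to a pinched $h$, and $\eta_i^{-1}R_{g_i}dV_{g_i}$ converges weakly to its measure $\mu$.
\end{corollary}

\begin{proof}
In the coordinates of Lemma~\ref{lem:chart} this follows from \eqref{eq:coord}, because the quadratic term is $O(\eta_i^2)$ in $L^1$. The change of coordinates alters $h$ by a Lie derivative $\mathcal L_V\delta$, which is annihilated by $\cR$.
\end{proof}

A \emph{chart} of radius $s$ at $x$ is a smooth local diffeomorphism $\Phi:B_s\to M$ with $\Phi(0)=x$. It need not be injective. Its \emph{error} is $\|\Phi^*g-\delta\|_{C^0}+s^\alpha[\Phi^*g]_\alpha$. For small $\eta>0$, define
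\[
\sigma(x)=\sup\{s:\text{there is a chart of radius $s$ at $x$ with error less than }\eta\}.
\]
Lifting paths and restricting charts shows that $\sigma(x')\geq\sigma(x)-2d(x,x')$. If $\sigma$ were infinite, the last estimate of Lemma~\ref{lem:chart}, applied to arbitrarily large charts, would make $g$ flat. Thus $\sigma$ is positive, finite and $2$-Lipschitz.

Appendix~\ref{app} provides a smooth metric $g_0$ and a smooth function $r$ with the following properties. After scaling so that $\sigma(x)=1$, there is a chart of radius $c$ at $x$ in which
\begin{equation}\label{eq:back}
\|g_0-\delta\|_{C^{30}}+\|g-\delta\|_{C^\alpha}\leq C\eta,\qquad\|r\|_{C^{30}}\leq C .
\end{equation}
Moreover $c\sigma\leq r\leq\sigma/100$ and $|\nabla r|\leq1/2$. In the rest of this section, distances, exponential maps and parallel transport refer to $g_0$. In particular $\sigma$ is $3$-Lipschitz.

We will use the following blow-up procedure. Take a sequence of manifolds with $\eta_i\to0$ and base points $x_i$. Let $\Omega$ be a star-shaped open set in the tangent space, and suppose $\sigma\circ\exp_{x_i}$ has a uniform positive lower bound on each compact subset of $\Omega$ for large $i$. By \eqref{eq:back} and the Jacobi equation, Corollary~\ref{cor:blow} applies to $\exp_{x_i}^*g_i$. We call the resulting $h$ and $\mu$ the \emph{linear limit} on $\Omega$.

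\subsection*{A lower bound for the curvature}
Define the continuous scale-invariant function
\[
E(x)=\eta^{-1}\sigma(x)^{2-n}\int_{|v|<\sigma(x)/10}\exp_x^*(R_g\,dV_g).
\]

\begin{proposition}\label{prop:lower}
There are $c,\eta_0>0$ such that $E\geq c$ on $M$ whenever $\eta\leq\eta_0$.
\end{proposition}

\begin{proof}
\emph{Points where $\sigma$ is almost minimal.} We first show that, for some $c_1>0$ and all small $\eta$,
\begin{equation}\label{eq:good}
\sigma\geq\tfrac12\sigma(x)\ \text{ on }B(x,10\sigma(x))\quad\Longrightarrow\quad E(x)\geq c_1 .
\end{equation}
Otherwise there is a sequence satisfying the hypothesis with $\sigma(x_i)=1$, $\eta_i\to0$ and $E(x_i)\to0$. The linear limit on $B_{10}$ has $\mu=0$ near the origin, so $\cR h=0$ everywhere by Lemma~\ref{lem:lin}(i). In the coordinates of Lemma~\ref{lem:chart}, the tensors $(g_i-\delta)/\eta_i$ are bounded in $C^{3\alpha/2}(B_4)$, and hence converge in $C^\alpha$. By Saint-Venant's theorem their limit is $\mathcal L_V\delta$ for a vector field $V$ with $V(0)=0$. By elliptic regularity $V$ is locally $C^{1,3\alpha/2}$. Precompose the charts with $z\mapsto z-\eta_iV'(z)$, where $V'$ is smooth, vanishes at $0$, and is sufficiently close to $V$ in $C^{1,\alpha}(B_3)$. For large $i$ this gives a chart of radius $2$ with error less than $\eta_i$, contradicting $\sigma(x_i)=1$.

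Let $Z=\{E\geq c_1\}$. From a point $x\notin Z$ we can move a distance at most $10\sigma(x)$ and halve $\sigma$. This process ends, because $\sigma$ has a positive minimum on closed balls. Thus
\begin{equation}\label{eq:Z}
d(x,Z)\leq20\sigma(x)\qquad\text{for all }x\in M .
\end{equation}

\emph{Arbitrary points.} Suppose that $\eta_i\to0$ and $E(x_i)\to0$. Let $z_i\in Z$ be nearest to $x_i$, and scale so that $\sigma(z_i)=1$. Put $L_i=d(x_i,z_i)$ and $b=L_i-d(x_i,\cdot)$. Then $\sigma\geq b/20$ by \eqref{eq:Z}. Use normal coordinates at $z_i$, with $e_n$ tangent to a minimizing segment toward $x_i$. Since $E(z_i)\geq c_1$, every linear limit has $\mu(B_{1/5})>0$.

Suppose $L_i$ is bounded. On the segment, $\sigma\geq\max(b/20,1-3b)\geq1/61$. Hence there is a linear limit on the union of $B_{1/5}$ and a fixed thin neighborhood of the segment. Its measure vanishes near the far end, because $E(x_i)\to0$. This contradicts Lemma~\ref{lem:lin}(i).

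We may therefore assume $L_i\to\infty$. Let $z$ satisfy $b(z)\geq0$. At distance $t$ from $z$ along a minimizing segment toward $x_i$, we have $\sigma\geq\max(\sigma(z)-3t,t/20)$. Since $|\Rm(g_0)|\leq C\eta_i\sigma^{-2}$, second variation gives, in the sense of support functions,
\begin{equation}\label{eq:bconv}
\nabla^2b(z)\geq-\bigl(d(x_i,z)^{-1}+C\eta_i\sigma(z)^{-1}\bigr)g_0 .
\end{equation}
Fix $v$ with $v_n>0$, and consider $b(\exp tv)$ for $0\leq t\leq1$. It vanishes at $0$ and has right derivative at least $v_n$ there. As long as it is at least $tv_n/2$, we have $\sigma\geq\max(1-3t|v|,tv_n/40)$, so its second derivative is at least $-o(1)$ by \eqref{eq:bconv}. It follows that $b(\exp v)\geq v_n/2$ and $\sigma(\exp v)\geq v_n/40$ for large $i$, locally uniformly in $v$.

So there is a linear limit on $B_{1/5}\cup\{v_n>0\}$. Lemma~\ref{lem:chart}, applied in a chart of radius $v_n/80$ at $\exp v$, gives $\mu(B_{cv_n}(v))\leq Cv_n^{n-2}$. Parts (iii) and (i) of Lemma~\ref{lem:lin} now imply $\mu=0$, a contradiction.
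\end{proof}

\subsection*{Smoothing}
We convert this integral bound into a pointwise one. A direct mollification of $g$ at a variable scale produces errors which are not controlled by the nearby curvature. We therefore mollify at a much smaller scale first, and then add a term built from the Ricci tensor.

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Let $\chi\geq0$ be a smooth radial function of integral one, positive exactly on $B_1$, and put $\chi_s=s^{-n}\chi(\cdot/s)$. Let $\psi_s$ be the radial function supported in $\overline{B_s}$ whose Laplacian is $\chi_s$ minus the Dirac mass at $0$. It exists by Newton's theorem and is integrable. Its derivative $\partial_s\psi_s$ is smooth, since its Laplacian is smooth. For either kernel $f_s$, a tensor field $S$ and a positive function $s$, put
\[
(f_s*S)(x)=\int_{T_xM}f_{s(x)}(v)\,P_v^{-1}S(\exp_xv)\,dv,
\]
where $P_v$ is radial parallel transport. For small constants $\rho,\tau>0$, define
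\[
g'=\chi_{\tau r}*g,\qquad\tilde g=g'-2\,\psi_{\rho r}*\Ric(g').
\]
We have $g'-g_0=\chi_{\tau r}*(g-g_0)$. Hence \eqref{eq:back} shows that, at scale $r$, the $C^{10}$ norm of $\tilde g-g_0$ is at most $C_{\rho,\tau}\eta$.

We claim that $\rho$ and $\tau$ can be fixed so that $\Ric_k(\tilde g)\geq c\eta r^{-2}$ for all small $\eta$. It suffices to check this on linear limits. So let $\eta_i\to0$ and $r(x_i)=1$, and take the linear limit $h$ on $B_{\sigma(x_i)/5}$. Along a subsequence, $r$ converges, and $(g'-\delta)/\eta_i$ and $(\tilde g-\delta)/\eta_i$ converge in $C^2(B_1)$ to tensors $h'$ and $\tilde h$ with
\[
|h'-h|\leq C\tau^\alpha,\qquad\tilde h=h'-2\,\psi_{\rho r}*\Ric(\cR h').
\]
The linearized second Bianchi identity gives $\cR(-2\Ric(T))=\Delta T$ for $T=\cR h'$. Therefore
\[
\cR\tilde h(0)=\int(\chi_\rho+\mathcal E)\,\cR h' ,
\]
where the matrix-valued kernel $\mathcal E$ collects the terms in which a derivative falls on $\rho r$. These involve only $\partial_s\psi_s$ and its derivatives. So $\mathcal E$ is smooth and supported in $\overline{B_\rho}$, with $|\mathcal E|\leq C\rho^{1-n}$ and $\|\mathcal E\|_{C^2}\leq C_\rho$. After integration by parts, replacing $h'$ by $h$ changes the integral by at most $C_\rho\tau^\alpha$. Hence
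\[
\Ric_k(\cR\tilde h(0))\geq\rho^{-n}\bigl(c\mu(B_{\rho/2})-C\rho\,\mu(B_\rho)\bigr)-C_\rho\tau^\alpha .
\]
By Lemma~\ref{lem:lin}(i) we can fix $\rho$ so that the bracket is at least $\frac c2\mu(B_{\rho/2})$. The same lemma and Proposition~\ref{prop:lower} give $\mu(B_{\rho/2})\geq c_\rho>0$. Choosing $\tau$ small proves the claim.

Now fix $\eta$ small in terms of $n,\varepsilon,\lambda$. Then $(\tilde g,r)$ has all the required properties for $l\leq5$. To control the higher derivatives, evolve the complete metric $r^{-2}\tilde g$ by the Ricci flow for a short fixed time \cite{Shi}. Mollify $\log r$ at a small fixed scale with respect to the result, and multiply the evolved metric by the square of the new $r$. These changes are as small as we wish in $C^2$, so they preserve the lower bound for $\Ric_k$ up to a factor two.
\end{proof}

\section{Collapsed limits and their Killing fields}\label{sec:limit}

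From now on $n\geq2k+2$. A \emph{degenerating sequence} is a sequence of pointed manifolds $(M_i,p_i)$ with controlled pairs $(g_i,r_i)$ having fixed constants, such that $r_i(p_i)\to0$ and the closed ball $\overline B(p_i,10)$ is compact and contains a point at distance $10$ from $p_i$. We do not assume that $M_i$ is complete. Our aim is to show that no such sequence exists. Constants may now depend on the sequence.

\subsection*{The limit space}
Since $\Ric\geq0$, a subsequence of the balls $B(p_i,5)$ has a Gromov--Hausdorff limit $(Y,p)$, and $r_i$ converges to a $1$-Lipschitz function $r$. The set $S=\{r=0\}$ contains $p$. Any two points of $B(p,2)$ are joined by a limit of minimizing geodesics, which we call a \emph{segment}. Segments satisfy Lemma~\ref{lem:index}(iii). Hence $B(p,2)\setminus S$ is dense in $B(p,2)$ and lies in one component $Y^\circ$ of $Y\setminus S$.

The metrics $r_i^{-2}g_i$ have uniform bounds on the curvature and all its derivatives. The theory of collapse with bounded curvature, which is local, therefore applies over $Y^\circ$. We use it in the following form.

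\begin{theorem}[Fukaya \cite{Fuk}, Cheeger--Fukaya--Gromov \cite{CFG}; see also \cite{Lott,NT}]\label{thm:cfg}
After passing to a subsequence, $Y^\circ=U/\cG$. Here $U$ is a Riemannian $n$-manifold, a disjoint union of smooth limits of balls in tangent spaces of $M_i$ with their pulled-back metrics. The closed pseudogroup $\cG$ of local isometries of $U$ is generated by the limits of transition maps. Moreover:
\begin{enumerate}
\item[(i)] The Killing fields whose local flows lie in $\cG$ form a locally constant sheaf $\fn$ of nilpotent Lie algebras, which spans the tangent spaces of the orbits. The isotropy groups are compact, and the slice theorem holds.
\item[(ii)] Over any relatively compact open subset of $Y^\circ$, the manifold $M_i$ carries for large $i$ a locally constant sheaf $\fn_i$ of vector fields. Its monodromy has determinant $\pm1$, and its lifts to the tangent balls converge smoothly to $\fn$.
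\end{enumerate}
\end{theorem}

The sheaf in (ii) is the pure nilpotent structure of \cite{CFG}. The frame bundle of $M_i$ fibers over its limit, with nilmanifold fibers and affine structure group, and $\fn_i$ consists of the right-invariant fields along the fibers. Its monodromy preserves a lattice. These fields are Killing for metrics with the same local limit, and the fiber dimension is the rank of $\fn$. This gives the convergence.

Let $N$ be the rank of $\fn$. We identify functions on $Y^\circ$ with invariant functions on $U$. The bounds \eqref{eq:control} hold on $U$. A segment with endpoints in $Y^\circ$ lifts, piecewise modulo $\cG$, to a geodesic which is orthogonal to the orbits and has no interior conjugate points. The support functions $\bar d$, inequality \eqref{eq:index} and Lemma~\ref{lem:index} apply to these lifts.

A \emph{$\cG$-loop} is a cyclic chain of paths in $U$ joined by elements of $\cG$. It is a limit of loops in $M_i$, and the monodromy of $\fn$ along it is the limit of the monodromies of $\fn_i$. By (ii), the volume
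\[
w=|X_1\wedge\dots\wedge X_N|
\]
of a basis of $\fn$, continued along paths, is a single-valued function on $Y^\circ$. If $X\in\fn$ vanishes at $x$, then $\operatorname{ad}X$ is nilpotent and is skew for the norm $(|Z(x)|^2+|\nabla Z(x)|^2)^{1/2}$. So $X$ is central. It follows from the slice theorem that the zero set of $w$ in $U$ is a locally finite union of submanifolds of codimension at least two. In particular the principal orbits have dimension $N$.

Fix $y\in B(p,1/2)\setminus S$, and put $f=d(y,\cdot)$ and $L_0=d(y,S)$.

\begin{lemma}\label{lem:shrink}
Let $\gamma$ be a segment in $Y^\circ$, and let $X_1,\dots,X_j$ be sections of $\fn$ along it, with $j\geq k$. Wherever $W=|X_1\wedge\dots\wedge X_j|$ is positive,
\begin{equation}\label{eq:wedge}
\frac d{dt}\log W(\gamma(t))\leq jI(t).
\end{equation}
If $W$ is single-valued on $Y^\circ$, then $W\leq Cr^\theta$ on $Y^\circ\cap\{L_0/2\leq f\leq2L_0\}$.
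\end{lemma}

\begin{proof}
The distance from $\gamma(0)$ is constant on orbits. So the restriction of $\bar d$ to the orbit of $\gamma(t)$ has a local minimum there. For $X\in\fn$ this gives
\[
0\leq\nabla^2\bar d(X,X)+\langle\gamma',\nabla_XX\rangle=\nabla^2\bar d(X,X)-\tfrac12\tfrac d{dt}|X|^2 .
\]
Summing over an orthonormal basis of the span of the $X_i$ proves \eqref{eq:wedge}.

Let $\gamma$ run from $y$ to $x$, with length $L\in[L_0/2,2L_0]$. By compactness we may assume $r(x)\leq\theta L/4$. By Lemma~\ref{lem:index}(iii), the point $\gamma(L-\theta L/4)$ lies in a fixed compact subset of $Y^\circ$, on which $W$ is bounded. For larger $t$ we have $r(\gamma(t))\leq r(x)+L-t\leq\theta t$, so $I(t)\leq-\theta/(r(x)+L-t)$. Integrating \eqref{eq:wedge} gives the bound.
\end{proof}

\subsection*{Removing the monodromy}

\begin{proposition}\label{prop:mono}
If a degenerating sequence exists, then there is one for which either $N\leq k+1$, or $\fn$ is spanned by an $N$-dimensional space $\ft$ of commuting $\cG$-invariant Killing fields on $U$.
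\end{proposition}

\begin{proof}
Assume $N\geq k+2$. Choose $q\in S$ with $d(y,q)=L_0$. For small $\xi>0$, put
\[
\ell=\sqrt{\xi^2+d(q,\cdot)^2},\qquad\varphi=f+\frac\theta{8n}\,\ell,\qquad Q=B(q,100n\xi/\theta).
\]
We use the same letters on $M_i$, with points $y_i\to y$ and $q_i\to q$. Fix $\xi$ so small that $r<\theta f/2$ and $L_0/2<f<2L_0$ on $\overline Q$. We have $\varphi<L_0+2\xi$ on $\overline B(q,\xi)$, and
\begin{equation}\label{eq:lens}
\{f\geq L_0-2\xi,\ \varphi\leq L_0+4\xi\}\subset B(q,48n\xi/\theta).
\end{equation}

\emph{Step 1: Morse theory on $M_i$.} We claim that, for large $i$, a loop in $\{f\leq L_0-\frac32\xi\}$ which is contractible in $\{\varphi\leq L_0+\frac52\xi\}$ is contractible in $\{f\leq L_0-\frac12\xi\}$.

By \eqref{eq:index} and Lemma~\ref{lem:index}(ii), $f$ has upper support functions on $Q$ whose Hessians have trace at most $-k\theta/r$ on every $(k+1)$-plane. For $\ell$ the corresponding bound is $(k+1)/\ell$, and $r\leq2\ell$ for large $i$. So for both $f$ and $\varphi$ these traces are uniformly negative on $Q$. By Wu's approximation theorem \cite{Wu}, such functions can be uniformly approximated by smooth functions whose Hessians have negative trace on all $(k+1)$-planes over a given compact subset of $Q$. Let $\hat f,\hat\varphi$ be such approximations, for a compact neighborhood of the set in \eqref{eq:lens}.

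Choose generic values $t_0$ near $L_0-\xi$ and $t_1$ near $L_0+3\xi$. Then $\Sigma=\{\hat f\geq t_0,\ \hat\varphi\leq t_1\}$ is a compact manifold with two faces meeting transversally. The function
\[
u=\frac{\hat f-t_0}{(\hat f-t_0)+(t_1-\hat\varphi)}
\]
equals $0$ on one face and $1$ on the other. It has no critical points near the faces, and near their intersection it is an angular coordinate. At an interior critical point, its Hessian is a positive multiple of $(1-u)\nabla^2\hat f+u\nabla^2\hat\varphi$, and so has at least $n-k\geq3$ negative eigenvalues. Perturb $u$ to a Morse function. Up to homotopy, the set
\[
\{\hat f\leq t_0\}\cup\Sigma=\{\hat f\leq t_0\}\cup\{\hat\varphi\leq t_1\}
\]
is then obtained from $\{\hat f\leq t_0\}$ by attaching cells of dimension at least three. This proves the claim.

\emph{Step 2: moving loops away from $S$.} Let $\omega$ be a $\cG$-loop over $\overline B(q,\xi)$ which is a limit of loops $\omega_i$ contractible in $B(q_i,\xi)$. We claim that $\fn$ has trivial monodromy along $\omega$.

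After a small homotopy, $w\geq w_0>0$ on $\omega$. Consider the invariant vector field $V=\nabla\log w$. By \eqref{eq:wedge} and first variation, the upper derivatives along $V$ satisfy, on $Q$,
\[
Vf\leq-N\theta/r,\qquad V\ell\leq N/\ell\leq N/r .
\]
For the second inequality, apply \eqref{eq:wedge} to a segment from $q$ with a short initial piece removed, and let the length of that piece tend to zero. Thus $V\varphi<0$ as well.

Multiply $V$ by a nonnegative invariant cutoff which is supported in $Q$ and equals one on the ball in \eqref{eq:lens}. Along the resulting flow, $w$ does not decrease, while $f$ and $\varphi$ do not increase. By Lemma~\ref{lem:shrink}, $\{w\geq w_0\}\cap\overline Q$ is compact in $Y^\circ$, so $\omega$ can be moved for all time. By \eqref{eq:lens}, $f$ decreases at a definite rate until $f<L_0-2\xi$.

We have deformed $\omega$ into $\{f<L_0-2\xi\}$, within a compact subset of $Y^\circ\cap\{\varphi<L_0+2\xi\}$. The vector fields defined in the same way from $\fn_i$ converge to the one just used. Their flows deform $\omega_i$ into $\{f\leq L_0-\frac32\xi\}$, inside both $\{\varphi\leq L_0+\frac52\xi\}$ and the domain of $\fn_i$. By Step 1 the deformed loop is contractible in $\{f\leq L_0-\frac12\xi\}$. Since $L_0=d(y,S)$, this set lies over a compact subset of $Y^\circ$, so $\fn_i$ is defined on it too. Hence $\fn_i$ has trivial monodromy along $\omega_i$, and the claim follows in the limit.

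\emph{Step 3: passing to covers.} Take the universal covers of $B(q_i,\xi)$, based at lifts of $q_i$, and multiply distances by $20/\xi$. This is a degenerating sequence. Its transition maps are also transition maps of $M_i$, so its Killing sheaf is a locally constant subsheaf of the pullback of $\fn$. Every loop in the cover projects to a loop contractible in $B(q_i,\xi)$. By Step 2 the new sheaf has trivial monodromy. It is therefore spanned by global fields invariant under the new pseudogroup. These fields are invariant under each other's flows, so they commute.
\end{proof}

\subsection*{Orbits of small dimension}
We now work with the sequence given by Proposition~\ref{prop:mono}, and define $y,f,L_0$ for its limit. Put $B=\{f\leq L_0\}\setminus S$.

In the second case of the proposition, the common zero set in $U$ of a subspace $\fh\subset\ft$ is invariant and totally geodesic, and $\ft$ is tangent to it. A \emph{stratum with kernel $\fh$} is a component $F$ of the image of this zero set in $Y^\circ$ on which no larger subspace vanishes identically. We compute on its preimage in $U$, and $\dim F$ means the dimension of that preimage. A generic point of $F$ has isotropy algebra $\fh$, so $\dim F\geq N-\dim\fh$. The weights of $\fh$ on the normal bundle are constant along $F$. In both cases of the proposition, we regard $Y^\circ$ as a stratum with kernel zero.

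\begin{proposition}\label{prop:stratum}
There is a stratum $F$, with kernel $\fh$, such that $\inf_{F\cap B}r=0$ and $N-\dim\fh\leq k+1$.
\end{proposition}

\begin{proof}
We have $\inf_Br=0$. Among the strata with $\inf_{F\cap B}r=0$, choose one with $\dim\fh$ maximal, and suppose that $N-\dim\fh\geq k+2$. We will use the following consequence of \eqref{eq:index} and Lemma~\ref{lem:index}(ii):
\begin{itemize}
\item[$(*)$] On a stratum of dimension at least $k+1$, the function $f$ has no local minimum at a point where $r\leq\theta f$.
\end{itemize}
Note that every point of $B$ with sufficiently small $r$ satisfies $f\geq L_0/2$ and $r\leq\theta f$.

Choose a complement $\ft'$ of $\fh$ in $\ft$ and a Euclidean norm $\|\cdot\|$ on it. Define the continuous function
\[
m(x)=\min\{|X(x)|^2:X\in\ft',\ \|X\|=1\}.
\]

\emph{Step 1: $m$ has zeros in $F\cap B$ with arbitrarily small $r$.} Suppose instead that $m>0$ on $F\cap B\cap\{r\leq s\}$ for some small $s$. Let $m_0>0$ be a lower bound for $m$ on the compact set $F\cap B\cap\{r=s\}$. Lemma~\ref{lem:shrink}, applied to a basis of $\ft'$, shows that $m\to0$ as $r\to0$ in $B$. So there is $x_0\in F\cap B$ with $r(x_0)<s$ and $m(x_0)<m_0$. By $(*)$ we may assume $f(x_0)<L_0$.

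Choose $L_1\in(f(x_0),L_0)$, and a smooth nondecreasing function $\zeta$ on $[0,L_1)$ which vanishes on $[0,f(x_0)]$ and tends to infinity at $L_1$. The set $F\cap\{f\leq L_1,\ r\leq s\}$ is compact. So $\log m+\zeta(f)$ attains a minimum on it, at a point $x$ with $f(x)<L_1$ and $r(x)<s$. Let $X\in\ft'$ realize $m(x)$, and let $\bar d$ be the upper support function of $f$ at $x$.

The space $\ft'(x)\subset T_xF$ has dimension at least $k+2$. Hence so does its preimage under the endomorphism $\nabla X$ of $T_xF$. Choose orthonormal vectors $v_1,\dots,v_k$ in this preimage which are orthogonal to both $X(x)$ and $\nabla\bar d(x)$. Let $v$ be one of them, and write $\nabla_vX=-Z(x)$ with $Z\in\ft'$.

The function $\log|X|^2+\zeta(\bar d)$ on $F$ has a local minimum at $x$. Differentiating it along $v$ gives $Z(x)\perp X(x)$. Since $X$ is an eigenvector, with positive eigenvalue, of the quadratic form defining $m(x)$, the fields $X$ and $Z$ are also orthogonal in $\ft'$. Thus $\|X+tZ\|\geq1$. Let $c(t)$ be the geodesic with velocity $v$, which stays in $F$, and put $J(t)=(X+tZ)(c(t))$. Then $|J(t)|^2\geq m(c(t))$, so
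\[
\log|J(t)|^2+\zeta(\bar d(c(t)))
\]
has a local minimum at $t=0$.

At $t=0$ we have $J'=0$ and $J''=-R(X,v)v+2\nabla_vZ$. Since $X$ and $Z$ are commuting Killing fields,
\[
\langle\nabla_vZ,X\rangle=-\langle\nabla_XZ,v\rangle=-\langle\nabla_ZX,v\rangle=\langle\nabla_vX,Z\rangle=-|Z|^2\leq0 .
\]
The second derivative test therefore gives
\[
0\leq-2K(X,v)+\zeta'\,\nabla^2\bar d(v,v).
\]
Sum over $v_1,\dots,v_k$. The curvature terms have negative sum because $\Ric_k>0$. The Hessian terms have nonpositive sum by \eqref{eq:index} and Lemma~\ref{lem:index}(ii). This is a contradiction.

\emph{Step 2: a smaller stratum.} By Step 1 there are points $x_l\in F\cap B$ with $r(x_l)\to0$, whose isotropy algebras $\ft_l$ strictly contain $\fh$. The weights of $\ft_l$ on $T_{x_l}F$ have common kernel $\fh$. Choose a basis of $(\ft_l/\fh)^*$ among them and discard one element. The common kernel $\fh_l$ of the others has dimension $\dim\fh+1$, and it is the kernel of a stratum $F_l$ through $x_l$. We have $\dim F_l\geq N-\dim\fh-1\geq k+1$.

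By $(*)$, for large $l$ the infimum of $f$ on $F_l$ is less than $L_0$, and so it is attained. By $(*)$ again, it is attained in $\{f\leq L_0,\ r\geq\theta f\}$. This is a compact subset of $Y^\circ$, so by the slice theorem it meets only finitely many strata. One of the $F_l$ therefore contains infinitely many of the points $x_l$. This contradicts the maximality of $\dim\fh$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first exclude the stratum of Proposition~\ref{prop:stratum} by a volume estimate.

\begin{proposition}\label{prop:none}
If $n\geq2k+2$, there is no degenerating sequence.
\end{proposition}

\begin{proof}
Suppose there is one, and let $F$ and $\fh$ be as in Proposition~\ref{prop:stratum}. Put
\[
j=\dim\fh,\qquad d=n-N,\qquad D=d+j\geq n-k-1\geq k+1 .
\]
Choose points $x_l\in U$ over $F\cap B(p,2)$, with isotropy algebra $\fh$ and $r(x_l)\to0$. The normal space $\nu_l$ of the orbit at $x_l$ has dimension $D$. The identity component $H$ of the isotropy group is a torus with Lie algebra $\fh$. It acts on $\nu_l$ with weights that do not depend on $l$.

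The principal part of $Y^\circ$ is a $d$-manifold. Fix in it a small closed coordinate ball $O\subset B(p,2)$, with coordinates $u=(u_1,\dots,u_d)$. Over $O$, a fixed basis of $\fh$ is pointwise independent. Let $\vartheta_1,\dots,\vartheta_j$ be the dual one-forms which vanish on the orthogonal complement of its span. The $D$-form
\[
\Theta=du_1\wedge\dots\wedge du_d\wedge\vartheta_1\wedge\dots\wedge\vartheta_j
\]
is $\cG$-invariant and bounded over $O$.

Let $\mathcal V_l$ be the set of $v\in\nu_l$ with $|v|\leq4$ for which the geodesic $\exp(tv)$, continued by means of $\cG$, exists for $0\leq t\leq1$, has no conjugate point for $t<1$, and ends over $O$. This set is $H$-invariant, and $u\circ\exp$ is constant on $H$-orbits. Since $x_l$ is joined to every point of $O$ by a segment, $u\circ\exp$ maps $\mathcal V_l$ onto $u(O)$.

The differential of $\exp$ sends the linear vector field of $X\in\fh$ on $\nu_l$ to the Killing field $X$. So each $H$-orbit in $\mathcal V_l$ has dimension $j$, and $\vartheta_1\wedge\dots\wedge\vartheta_j$ pulls back to Haar measure on it. There are finitely many possible stabilizers, all determined by the weights. Hence the measure of such an orbit has a positive lower bound independent of $l$. The coarea formula gives
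\begin{equation}\label{eq:lower}
\int_{\mathcal V_l}|\exp^*\Theta|\geq c>0 .
\end{equation}

Now let $v\in\mathcal V_l$. For large $l$ we have $|v|\geq\frac12\min_Or$. Along the unit speed geodesic in direction $v$, take the Jacobi fields which vanish at $0$ and whose initial derivatives form an orthonormal basis of $\nu_l\cap v^\perp$. Let $\mathcal J(t)$ be the $(D-1)$-volume they span. Since $D-1\geq k$, the index lemma and \eqref{eq:index} give $(\log\mathcal J)'\leq(D-1)I(t)$. We have $I(t)\leq1/t$ always, and $I(t)\leq(1-\theta)/t$ for $t\geq r(x_l)$ by Lemma~\ref{lem:index}(i). So the Jacobian of $\exp|_{\nu_l}$ at $v$ is
\[
\frac{\mathcal J(|v|)}{|v|^{D-1}}\leq\Bigl(\frac{r(x_l)}{|v|}\Bigr)^{\theta}\leq Cr(x_l)^\theta .
\]
Thus the integral in \eqref{eq:lower} tends to zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:global}]
Suppose $g$ is not flat, and let $(\tilde g,r)$ be given by Theorem~\ref{thm:reg}. The metric $\tilde g$ is complete. We claim that
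\[
\diam(M,\tilde g)\leq C(n,\varepsilon,\lambda)\inf_Mr .
\]
Otherwise there are such manifolds $M_i$, possibly all the same, and points $p_i$ with $\diam M_i/r_i(p_i)\to\infty$, where the value $\infty$ is allowed. After rescaling, $r_i(p_i)\to0$ and $\diam M_i\geq30$. This contradicts Proposition~\ref{prop:none}.

Hence $M$ is compact. Since $r$ is $1$-Lipschitz, we also have $\sup r\leq C\inf r$. The bounds \eqref{eq:control} now give Theorem~\ref{thm:global} with $\kappa=ka(\sup r)^{-2}$.
\end{proof}

\appendix
\section{The auxiliary metric}\label{app}

We construct $g_0$ and $r$ satisfying \eqref{eq:back}. The construction is related to the smoothing in \cite{PWY}, but we need estimates that are linear in $\eta$. All norms are taken at scale $\sigma$.

We show by induction on $j$ that there is a smooth metric $g^{(j)}$, and at each $x$ a chart of radius $s(x)=c_j\sigma(x)$, in which
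\[
\|g^{(j)}-\delta\|_{C^{j,\alpha}}+\|g-\delta\|_{C^\alpha}\leq C_j\eta .
\]
For $j=0$ take $g^{(0)}=g$. Assume the statement for $j$. After shrinking the charts, we may suppose that they are $g^{(j)}$-harmonic and that $\sigma$ varies on each by a factor close to one. When two charts meet over a point, path lifting gives a transition map. Its differential is everywhere $C\eta$-close to an orthogonal matrix, so by John's rigidity theorem \cite{John} the map is $C\eta$-close to a Euclidean motion. Its components solve $(g^{(j)})^{ab}\partial_a\partial_bu=0$, as do affine functions. Schauder estimates therefore give the same closeness in $C^{j+2,\alpha}$.

Choose a maximal family of points $x_b$ for which the balls $B(x_b,10^{-3}s(x_b))$ are disjoint, and let $\Phi_b$ be their charts. The images of these charts have bounded overlap by volume comparison. Let $\zeta_b\geq0$ be a standard cutoff which equals one on $B_{s(x_b)/50}$ and is supported in $B_{s(x_b)/25}$. Define
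\[
g^{(j+1)}=\frac{\sum_b\Phi_{b*}(\zeta_b\delta)}{\sum_b\Phi_{b*}\zeta_b},
\]
where each push-forward sums over all preimages.

The number of terms may be large, but it is controlled by the denominator. Let $\#(t)$ count the preimages of $x$ in $B_{ts(x)}$ in the chart at $x$. By path lifting, the number of preimages of $x$ under $\Phi_b$ within distance $ts(x)$ of a given preimage in $B_{s(x_b)/20}$ lies between $\#(t/2)$ and $\#(2t)$, for $t\leq1/50$. Some $x_b$ is within $3\cdot10^{-3}s(x)$ of $x$, so the denominator is at least $\#(1/200)$ on $B(x,10^{-3}s(x))$. Covering each $B_{s(x_b)/20}$ by boundedly many sets of diameter less than $s(x)/400$ shows that at most $C\#(1/200)$ terms contribute there.

So in the chart at $x$, the metric $g^{(j+1)}$ is an average of metrics that are $C\eta$-close to $\delta$ in $C^{j+1,\alpha}$, with weights whose $C^{j+2,\alpha}$ norms have bounded sum. This completes the induction. Take $g_0=g^{(30)}$. For $r$, take a small fixed multiple of the average of the numbers $\sigma(x_b)$ with the weights used in the last step.

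\end{document}
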